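\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
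\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\divi}{div}

\title{Varieties of globally $F$-regular type are of Calabi--Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a normal complex projective variety of dense globally $F$-regular type is of Calabi--Yau type, in every dimension. If it is also potentially klt, then it is of Fano type.
\end{abstract}

\maketitle

\section{Introduction}

Varieties of Fano type and of Calabi--Yau type are defined by the existence of a mildly singular anti-canonical boundary (see Definition \ref{df:types}). Schwede and Smith proposed that such a boundary can be detected by the Frobenius morphisms of the reductions modulo $p$.

\begin{conjecture}[{\cite[Question 7.1]{SS}}]\label{cj:SS}
A normal projective variety in characteristic zero which is of globally $F$-regular type is of Fano type.
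\end{conjecture}

They proved the converse, and they showed that every globally $F$-regular variety carries a log Fano boundary. Its denominators depend on $p$, so it does not directly give a divisor in characteristic zero.

The conjecture is known for Mori dream spaces \cite{GOST}, for surfaces \cite{Oka,GT,HP}, and for smooth threefolds with $-K_X$ nef \cite{CKT}. To our knowledge, the literature does not settle whether $-K_X$ has an effective multiple, even for threefolds.

The purpose of this paper is to construct a log canonical anti-canonical boundary with no further assumption on $X$.

\begin{theorem}\label{th:main}
Let $X$ be a normal complex projective variety of dense globally $F$-regular type.
\begin{enumerate}
\item There is an effective $\bQ$-divisor $\Delta$ such that $K_X+\Delta\sim_\bQ0$ and $(X,\Delta)$ is log canonical. That is, $X$ is of Calabi--Yau type.
\item If $X$ is $\bQ$-Gorenstein and potentially klt, then $X$ is of Fano type.
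\end{enumerate}
\end{theorem}

Part (2) proves Conjecture \ref{cj:SS} for all $\bQ$-Gorenstein varieties which have nef anti-canonical divisor or admit a klt Calabi--Yau boundary. We do not prove the conjecture in general: what remains is to pass from log canonical to klt in (1). One of our inputs, Theorem \ref{th:phase}, comes from the recent preprint \cite{OAI}. It is used only in Proposition \ref{pr:termination}.

The proof follows the plan of Okawa \cite{Oka}, which is to reach a nef model by an anti-canonical MMP and to lift sections by vanishing. In higher dimensions we do not know how to run the $(-K_X)$-MMP, and we modify the plan as follows.

Frobenius splittings show that $-K_X$ is pseudo-effective and that its asymptotic base locus is log canonical. We extract finitely many divisors along which it is nearly non-klt, and call their sum $S$. The main step, Proposition \ref{pr:comparison}, is that $S$ can be chosen to control all valuations at once. This makes $-(K+S)$ a limit of adjoint divisors, so the $-(K+S)$-MMP can be run. It terminates by Proposition \ref{pr:termination}. Finally we show that the resulting nef divisor stays nef modulo $p$, that it is semi-ample there, and that its sections lift (Corollary \ref{cr:semiample}).

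Several methods are borrowed. Raising coefficients to $1$ by the ACC theorems is taken from Birkar \cite{Bir19}. The cutting procedure in Lemma \ref{lm:length} is that of Cascini, Tanaka and Xu \cite{CTX}. The countability argument in Proposition \ref{pr:termination} adapts the one given in \cite{OAI} for the canonical MMP of a smooth variety. For the anti-canonical MMP of potentially klt pairs, see \cite{CJL}.

\section{Preliminaries}

Varieties in characteristic zero are defined over $\bC$. We use the minimal model theory of \cite{KM,BCHM} and the theory of valuations of \cite{JM}. The log discrepancy of a valuation $v$ is $A_{X,\Delta}(v)$. A \emph{divisorial valuation} is a positive real multiple of some $\ord_E$.

\subsection{Definitions and quoted results}

For a big $\bQ$-Cartier divisor $M$, put $\sigma_v(M)=\inf\{v(D): 0\le D\sim_\bQ M\}$. For a pseudo-effective $\bR$-class, take the limit after adding small ample classes. The function $\sigma_v$ is convex, homogeneous and lower semicontinuous, and it vanishes on nef classes \cite[Chapter III]{Nak}.

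\begin{definition}\label{df:types}
A normal projective variety $X$ is \emph{of Fano type} if $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample for some $\bQ$-divisor $\Delta\ge0$. It is \emph{of Calabi--Yau type} if $(X,\Delta)$ is lc and $K_X+\Delta\sim_\bQ0$ for some $\bQ$-divisor $\Delta\ge0$. A $\bQ$-Gorenstein $X$ is \emph{potentially klt} \cite{CP} if $-K_X$ is pseudo-effective and
\[
\inf_E\bigl(A_X(E)-\sigma_E(-K_X)\bigr)>0 ,
\]
where $E$ runs over the prime divisors over $X$.
\end{definition}

\begin{definition}
A normal variety $X$ in characteristic $p$ is \emph{globally $F$-regular} if for every effective divisor $D$ the map $\cO_X\to F^e_*\cO_X(D)$ splits for some $e$. A complex variety is \emph{of dense globally $F$-regular type} if it has a model over a finitely generated subring of $\bC$ whose fibres over a Zariski dense set of closed points are globally $F$-regular. Globally $F$-regular type is the stronger condition that this holds at all closed points of a dense open set.
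\end{definition}

\begin{theorem}\label{th:quoted}
Fix $n$. The following hold in dimension at most $n$.
\begin{enumerate}
\item \cite[Theorems 1.1 and 1.5]{HMX} Every small enough rational $\eta>0$ has the following properties, where $S$ denotes a reduced divisor. If $Y$ is $\bQ$-factorial and $(Y,(1-2\eta)S)$ is lc, then $(Y,S)$ is lc. There is no projective lc pair $(F,bS)$ with $S\ne0$, $K_F+bS\equiv0$ and $1-2\eta\le b<1$.
\item \cite[Theorem 1.8]{Bir19} There is $N$ with the following property. Let $Y\to V$ be a birational contraction of Fano type, and let $(Y,S)$ be lc with $S$ reduced and $-(K_Y+S)$ nef over $V$. Then locally over $V$ there is an lc pair $(Y,S^+)$ with $S^+\ge S$ and $N(K_Y+S^+)\sim0$.
\item \cite[Theorem 1.1]{Xu} On a klt germ, the log canonical threshold of a graded sequence of ideals, if finite, is computed by some quasi-monomial valuation.
\item \cite{Kaw}, \cite[\S8.6]{Kol07} Let $(U,\Gamma)$ be a projective $\bQ$-pair which, outside a closed set $\cN$, is lc with exactly one lc place. Let $V^\nu$ be the normalization of its centre, and let $H$ be an ample $\bQ$-divisor. Then $(K_U+\Gamma+H)|_{V^\nu}\sim_\bQ K_{V^\nu}+B$, where $B\ge0$ and $(V^\nu,B)$ is klt outside the preimage of $\cN$.
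\item \cite[II.5.8]{Kol96} In any characteristic, let $\gamma$ be a smooth projective curve in the smooth locus of a normal projective variety $V$, with $K_V\cdot\gamma<0$. For a nef $\bR$-divisor $G$ there is a rational curve $C$ with $G\cdot C\le 2n\,G\cdot\gamma/(-K_V\cdot\gamma)$.
\end{enumerate}
\end{theorem}

We fix $\eta<1/4$ as in (1).

\begin{theorem}[{\cite[\S3, Local phase assertion]{OAI}}]\label{th:phase}
Let $(V_k,o_k)$ be a sequence of Gorenstein klt germs of a fixed dimension $n\ge2$, with $o_k$ closed. Let $\gamma_k$ be an automorphism of finite order of an affine representative of $V_k$. Assume that it fixes $o_k$ and that the canonical sheaf has a semi-invariant generator. After passing to a subsequence, there are $C>0$, an integer $\ell>0$, and divisorial valuations $w_k$ centred at $o_k$ such that $A_{V_k}(w_k)\le C$ and
\[
w_k(h)\equiv\ell\alpha \pmod{\bZ}
\]
for every nonzero rational function $h$ with $\gamma_k^*h=e^{2\pi i\alpha}h$.
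\end{theorem}

\subsection{Reduction modulo $p$}

Let $X$ be of dense globally $F$-regular type, with a model over $R\subset\bC$. Let $T\subset\Spec R$ be the dense set in the definition. Fix an ultrafilter on $T$ containing the trace of every nonempty open subset of $\Spec R$. The words \emph{almost all $\mu$} and the symbol $\lim_\mu$ refer to this ultrafilter.

Let $k_\mu$ be the algebraic closure of the residue field at $\mu$. The ultraproduct of the $k_\mu$ is an algebraically closed field of cardinality $2^{\aleph_0}$ containing $R$, and we identify it with $\bC$ over $R$. Then every complex variety $U$, together with finitely many divisors and morphisms, has reductions $U_\mu$ over $k_\mu$. Almost all of them are geometric closed fibres of any given model of $U$, and lie over any given dense open subset of its base. Conversely, subvarieties or morphisms of the $U_\mu$ of degree bounded independently of $\mu$ are the reductions of a subvariety or morphism over $\bC$.

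We write $\Gamma_\mu\to M$ if the $\bQ$-Cartier divisors $\Gamma_\mu$ on $U_\mu$ are numerically equivalent to real combinations of finitely many fixed Cartier divisors on $U$, and these combinations converge to $M$.

\begin{lemma}\label{lm:transfer}
Let $M$ be an $\bR$-Cartier divisor on a normal projective variety $U$.
\begin{enumerate}
\item If $M$ is pseudo-effective, then so is $M_\mu$ for almost all $\mu$.
\item If $0\le\Gamma_\mu\to M$, then $M$ is pseudo-effective and $\sigma_E(M)\le\lim_\mu\ord_E\Gamma_\mu$ for every prime divisor $E$ over $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix one flat model and apply the semicontinuity of $h^0$ to the multiples of the big $\bQ$-divisors near $M$.

For (2) we may assume that $U$ is smooth of dimension $n$ and that $E\subset U$. Let $H$ be very ample. Choose Cartier divisors $D_m$ such that $D_m-mM-K_U-nH$ is ample and $D_m/m\to M$. For fixed $m$ and almost all $\mu$, the twisted test ideal $\tau(m\Gamma_\mu)\otimes\cO(D_m)$ is globally generated \cite{Mus,Sch}. So $|D_{m,\mu}|$ has a member of multiplicity at most $m\ord_E\Gamma_\mu$ along $E$. The numbers $h^0(D_m-jE)$, $j\ge0$, are the same on $U$ and on almost all $U_\mu$. Hence $|D_m|$ has a member of multiplicity at most $m\lim_\mu\ord_E\Gamma_\mu$. Now let $m\to\infty$.
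\end{proof}

Let $U$ be projective, $\bQ$-factorial and klt, and let $\cN\subsetneq U$ be closed. We say that a class $M$ is \emph{lc off $\cN$} if it is pseudo-effective and $\sigma_E(M)\le A_U(E)$ whenever the centre of $E$ is not contained in $\cN$. If $\cN=\emptyset$, we say that $M$ is \emph{lc}.

\begin{lemma}\label{lm:members}
Let $U$ be as above, let $M$ be pseudo-effective, and let $M+H$ be ample. Suppose that $0<t<1$ and that $M+tH$ is a $\bQ$-divisor. For large divisible $m$, the base ideal $\fb$ of $|m(M+tH)|$ satisfies
\[
v(\fb)/m\le(1-t)\sigma_v(M)+\tfrac t2A_U(v)
\]
for all divisorial $v$. In particular, if $M$ is lc off $\cN$, then some $0\le\Gamma\sim_\bQ M+tH$ is klt off $\cN$.
\end{lemma}

\begin{proof}
By convexity, $\sigma_v(M+tH)\le(1-t)\sigma_v(M)$. Since $M+tH$ is big, there is an effective divisor $G$ on a resolution, independent of $m$, with $v(\fb)\le m\sigma_v(M+tH)+v(G)$. This follows from \cite[11.2.21]{Laz} and subadditivity. As $U$ is klt, $v(G)/A_U(v)$ is bounded. The last assertion follows from Bertini's theorem.
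\end{proof}

\begin{lemma}\label{lm:birational}
Let $X$ be normal and projective, with almost all $X_\mu$ globally $F$-regular. Almost all $Y_\mu$ are then globally $F$-regular in each of the following cases.
\begin{enumerate}
\item There is a birational contraction $X\dashrightarrow Y$.
\item $Y\to X$ is projective and birational, $Y$ is klt, and $K_Y$ is nef over $X$.
\item $X$ is $\bQ$-factorial and klt, and $Y\to X$ is a projective birational morphism whose exceptional divisors $E$ satisfy $A_X(E)-\sigma_E(-K_X)<1$.
\end{enumerate}
Moreover, if $X$ is $\bQ$-factorial and klt, then $-K_X$ is lc.
\end{lemma}

\begin{proof}
A splitting of $\cO\to F^e_*\cO(D)$ corresponds to an effective divisor in $|(1-p^e)K-D|$. For $D=0$ it gives an lc pair $(X_\mu,\Delta_\mu)$ with $K+\Delta_\mu\sim_\bQ0$ \cite{HW,SS}. So the last assertion follows from Lemma \ref{lm:transfer}.

Case (1) holds because splittings extend over subsets of codimension two.

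In case (2), $K_Y$ is semi-ample over $X$, so it stays nef over $X_\mu$. Let $D\ge0$ be a Cartier divisor on $X_\mu$. By the negativity lemma, the divisor on $Y_\mu$ of a splitting along $D$ is effective. Hence $Y_\mu$ splits along the pull-back of $D$. Every effective divisor on $Y_\mu$ is contained in such a pull-back.

In case (3), Lemma \ref{lm:transfer} shows that every exceptional divisor has positive coefficient in the crepant pull-back of $\Delta_\mu$. So $Y_\mu$ splits along their sum. The complement of this sum is globally $F$-regular, and \cite[Theorem 3.9]{SS} applies.
\end{proof}

\subsection{Nef divisors}

On a globally $F$-regular projective variety, nef line bundles have no higher cohomology \cite[Corollary 4.3]{Smi}. We need the following base point free theorem.

\begin{proposition}\label{pr:bpf}
A nef Cartier divisor $L$ on a globally $F$-regular projective variety $Y$ over an algebraically closed field is semi-ample.
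\end{proposition}

\begin{proof}
Let $n=\dim Y$ and $q=p^e$. By vanishing and Castelnuovo--Mumford regularity, there is a very ample $H$ such that $H+mL$ is free for all $m\ge0$.

The section ring of $H$ is strongly $F$-regular \cite[Proposition 5.3]{SS}. Let $\fm$ be its irrelevant ideal. There is $e_0$ such that every homogeneous element outside $\fm^{[q/p^{e_0}]}$ generates a free summand of the $e$-th Frobenius push-forward (\cite{AL}, see also \cite[\S5]{PT}). Thus:
\begin{equation}\label{eq:split}
\parbox{.8\textwidth}{if $k<q/p^{e_0}$ and $0\ne s\in H^0(kH)$, then there is $\varphi\colon F^e_*\cO(kH)\to\cO$ with $\varphi(s)=1$.}
\end{equation}

Fix a closed point $x$, and put $\Lambda=\cO_{Y,x}/\fm_x^{[q]}$. It has dimension $O(q^n)$. Choose $h\in H^0(H)$ not vanishing at $x$, and a generator $t$ of $\cO(L)$ at $x$. Let $V_{k,j}\subset\Lambda$ be the image of $H^0(kH+jqL)$ after division by $h^kt^{jq}$, and put $V_k=\sum_{j\ge1}V_{k,j}$. Then $V_k\subset V_{k+1}$. Since $H+qL$ is free, $V_{1,1}$ contains a unit $u$, and
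\[
uV_k\subset V_{k+1},\qquad uV_{k-1,0}\subset V_k .
\]

Let $l=\lfloor q/3p^{e_0}\rfloor$. There is $k\in[l,2l]$ with $d:=\dim V_{k+1}/V_k=O(q^{n-1})$. The subspace $V_k\cap u^{-1}V_k$ has codimension at most $d$ in $V_k$. It therefore has codimension at most $d$ in $u^{-1}V_k$, which contains $V_{k-1,0}$. By \eqref{eq:split}, $H^0((k-1)H)$ injects into $\Lambda$, so $\dim V_{k-1,0}$ grows like $q^n$. Hence $V_{k-1,0}\cap V_k\ne0$ for large $q$.

We obtain $0\ne s\in H^0(kH)$ and finitely many $s_j\in H^0(kH+jqL)$, $j\ge1$, with
\[
s\equiv\sum_j s_j/t^{jq}\pmod{\fm_x^{[q]}}.
\]
Take $\varphi$ as in \eqref{eq:split}, and let $\varphi_j$ be its twist by $\cO(jL)$. Then $1\equiv\sum\varphi_j(s_j)/t^j$ modulo $\fm_x$. So one of the sections $\varphi_j(s_j)\in H^0(jL)$ does not vanish at $x$.
\end{proof}

In general, nefness is lost under reduction modulo $p$ (see \cite{CKT}). We show next that it is preserved when $-K$ is lc. For a closed subset $V$ of a projective variety, $\NE(V)$ denotes the closed cone spanned by the classes of the curves in $V$.

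\begin{lemma}\label{lm:length}
Let $U$ be a normal projective $n$-fold over an algebraically closed field of characteristic $p$, with $K_U$ $\bQ$-Cartier of index prime to $p$. Let $\Theta\ge0$ be $\bQ$-Cartier and let $L$ be Cartier. Let $R$ be an exposed ray of $\NE(U)$ with
\[
L\cdot R<0,\qquad (K_U+\Theta)\cdot R\le(2n+1)L\cdot R .
\]
Then there is a subvariety $V$ with $R\subset\NE(V)$ such that $(U,\Theta)$ is not strongly $F$-regular at the generic point of $V$.
\end{lemma}

\begin{proof}
Let $H$ be very ample, and let $z\in R$ satisfy $H\cdot z=1$. Let $G$ be a nef $\bR$-divisor with $G^\perp\cap\NE(U)=R$. By the Nakai--Moishezon criterion there are positive-dimensional subvarieties on which $G$ is not big. Let $V$ be a maximal one, with dimension $d$ and generic point $\xi$.

Let $\gamma_\epsilon$ be the class $(G+\epsilon H)^{d-1}$ on $V^\nu$, rescaled to have $H$-degree $1$. Since $G^d\cdot V=0$, we have $G\cdot\gamma_\epsilon\to0$ as $\epsilon\to0$. So the image of $\gamma_\epsilon$ tends to $z$, and $R\subset\NE(V)$.

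Suppose that $(U,\Theta)$ is strongly $F$-regular at $\xi$. Let $b\Theta$ be Cartier. For large divisible $e$ and $q=p^e$, the trace gives a nonzero map
\[
\Psi_0\colon F^e_*\cO_U(N_0)\to\cO_V,\qquad N_0=(1-q)K_U-\lceil q/b\rceil b\Theta .
\]

We construct subschemes $U=W_0\supset\dots\supset W_{n-d}$, independent of $e$, such that all components of $W_l$ contain $V$ and have dimension $n-l$. By the maximality of $V$, $G$ is big on every component of $W_{l-1}$. Choose a Cartier divisor $G_l$ on $U$ which is big on these components and satisfies $G_l\cdot R<0$. After replacing $G_l$ by a multiple, there is $s_l\in H^0(W_{l-1},G_l)$ vanishing on $V$ but on no component. (Take a section on the reduced scheme and raise it to a power of $p$.) Let $W_l$ be the schematic closure of the zero scheme of $s_l$ in $\Spec\cO_{W_{l-1},\xi}$.

Suppose we have a nonzero map $\Psi_{l-1}\colon F^e_*\cO_{W_{l-1}}(N_{l-1})\to\cO_V$. Let $\nu_l<q$ be the largest integer such that $\Psi_l=\Psi_{l-1}(s_l^{\nu_l}\,\cdot\,)$ is nonzero, and put $N_l=N_{l-1}-\nu_lG_l$. The map $\Psi_l$ kills the ideal of $W_l$ at $\xi$. It therefore kills it everywhere, because $\cO_V$ is torsion free. So $\Psi_l$ is defined on $F^e_*\cO_{W_l}(N_l)$.

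The ideal $I$ of $V$ in $W_{n-d}$ is nilpotent. Choose $c$ such that all $I^j(cH)$ are globally generated, and consider the largest $j$ for which $\Psi_{n-d}$ is nonzero on $I^j$. Multiplication by a suitable section of $I^j(cH)$ gives a nonzero map
\[
F^e_*\cO_V(N_{n-d}-cH)\to\cO_V .
\]
It extends to the normalization. By duality, $(1-q)K_{V^\nu}-N_{n-d}+cH$ is linearly equivalent to an effective divisor. For small $\epsilon$ we have $G_l\cdot\gamma_\epsilon<0$ for all $l$. Intersecting with $\gamma_\epsilon$, dividing by $q$ and letting $q\to\infty$, we get
\[
K_{V^\nu}\cdot\gamma_\epsilon\le(K_U+\Theta)\cdot\gamma_\epsilon .
\]

Apply Theorem \ref{th:quoted}(5) to general complete intersection curves approximating these classes. For every $m\geq1$ we obtain a curve $C_m$ with
\[
(H+mG)\cdot C_m\le\frac{2n}{(2n+1)|L\cdot z|}+\frac1m .
\]
These curves have finitely many numerical classes, so $G\cdot C_m=0$ for large $m$. Then $C_m$ spans $R$ and $0<|L\cdot C_m|<1$, which is absurd.
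\end{proof}

\begin{lemma}\label{lm:multiplicity}
Let $U$ be projective, $\bQ$-factorial and klt, and let $0\le\Theta_\mu\to M$. Suppose that $(U_\mu,\Theta_\mu)$ is not strongly $F$-regular at the generic point of a subvariety $V_\mu$, of arbitrary degree. Then there is a prime divisor $E$ over $U$ with $\lim_\mu\ord_E\Theta_\mu>0$ whose centre contains $V_\mu$ for almost all $\mu$.
\end{lemma}

\begin{proof}
The test ideals $\tau(U_\mu,\Theta_\mu)$ become globally generated after a fixed twist \cite{Sch}. So there is a subvariety $B\subset U$ such that $B_\mu$ contains $V_\mu$ and is a component of the zero locus of this ideal.

Choose a general linear projection $\rho_\mu\colon U_\mu\to\bP^n$. Then $B_\mu$ is the only subvariety of $\Supp\Theta_\mu$ mapping onto $\rho_\mu(B_\mu)$. These projections define a finite morphism $\rho\colon U\to\bP^n$. Let $\Spec\cO$ be the preimage of an affine chart meeting $\rho(B)$.

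Let $\partial^{(\alpha)}$ be the divided partial derivatives on this chart. There is a nonzero polynomial $c$ such that all the operators $c^{|\alpha|}\partial^{(\alpha)}$ preserve $\cO$, and almost all $\cO_\mu$. Indeed, by the implicit function theorem one can take the square of the product of the discriminants of a set of algebra generators. Choose a rational $0<\delta<1$ such that $(\Spec\cO,\delta\divi c)$ is klt. Almost all its reductions are strongly $F$-regular \cite{Tak}.

Fix such a $\mu$, and work at the generic point of $B_\mu$. Let $b\Theta_\mu=\divi f$, and let $g$ be a polynomial defining $\rho_{\mu*}(b\Theta_\mu)$. Then $f$ divides $g$. Suppose that $g$ has multiplicity less than $b\delta/2$ along $\rho(B)_\mu$. Let $h$ be any nonzero polynomial. For large $q=p^e$, there is $\alpha$ with $|\alpha|\le\delta(q-1)$ such that $\partial^{(\alpha)}(hg^{\lceil q/b\rceil})$ is a unit. Thus $c^{|\alpha|}\partial^{(\alpha)}$, which is linear over $q$-th powers, sends $hg^{\lceil q/b\rceil}$ to a unit times $c^{|\alpha|}$. For suitable large $e$, a $p^{-e}$-linear map sends the latter to $1$. Every nonzero element of the local ring divides some $h$. Hence $(U_\mu,\Theta_\mu)$ is strongly $F$-regular at this point, a contradiction.

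So $\rho_{\mu*}\Theta_\mu$ has multiplicity at least $\delta/2$ along $\rho(B)_\mu$. The order of vanishing along $\rho(B)$ has finitely many extensions $E$ to $\bC(U)$. The multiplicity is the sum of the numbers $\ord_E\Theta_\mu$, weighted by the residue degrees. Only those $E$ with centre $B$ contribute, and one of them is as required.
\end{proof}

\begin{proposition}\label{pr:nef}
Let $U$ be projective, $\bQ$-factorial and klt. Let $L$ be a nef Cartier divisor, and let $M$ be lc off $\cN$. For almost all $\mu$, every extremal ray $R$ of $\NE(U_\mu)$ with $L\cdot R<0$ and $(K_U+M)\cdot R<0$ lies in $\NE(\cN_\mu)$.
\end{proposition}

\begin{proof}
We use induction on $n=\dim U$, the case $n=0$ being empty. Suppose that rays $R_\mu$ violate the assertion for almost all $\mu$. The conditions on $R_\mu$ are open, so by Straszewicz's theorem we may take them exposed.

If $K_U\cdot R_\mu\le0$, replace $M$ by $L$. Otherwise replace $M$ by $M+L$. The hypotheses are preserved, and now $M\cdot R_\mu\le L\cdot R_\mu$. Therefore
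\[
(K_U+(2n+3)M)\cdot R_\mu<(2n+2)L\cdot R_\mu .
\]
By Lemma \ref{lm:transfer}(1) there are $0\le\Theta_\mu\to M$ such that Lemma \ref{lm:length} applies to $(2n+3)\Theta_\mu$. Lemmas \ref{lm:multiplicity} and \ref{lm:transfer}(2) then give a resolution $\pi\colon W\to U$, a prime divisor $E\subset W$ and a rational $c>0$ such that $\pi^*M-cE$ is pseudo-effective and $R_\mu\subset\NE(\pi(E)_\mu)$.

Fix $\epsilon>0$. There are effective $\bQ$-divisors $\Gamma_0,\Gamma_1$ on $U$, with classes within $\epsilon$ of $M$, such that $(U,\Gamma_0)$ is klt off $\cN$ and $\ord_E\Gamma_1\ge c$. Put $\Gamma(s)=\Gamma_0+s\Gamma_1$. After the usual small ample perturbation of $\Gamma_0$, the coefficients of $\Gamma(s)$ on a log resolution reach $1$ at distinct values of $s$.

Take the first $s$ for which $R_\mu$ lies in the cone of the non-klt locus of $\Gamma(s)$, for almost all $\mu$. Then $0<s\le A_U(E)/c$. Let $V$ be the centre of the divisor whose coefficient reaches $1$ at $s$. Let $\cN'$ be the non-klt locus for parameters slightly smaller than $s$. Since $R_\mu$ is extremal,
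\begin{equation}\label{eq:ray}
R_\mu\subset\NE(V_\mu),\qquad R_\mu\not\subset\NE(\cN'_\mu).
\end{equation}
By Theorem \ref{th:quoted}(4), $V^\nu$ carries an effective $B$, klt off $\cN'$, such that $K_{V^\nu}+B$ is the restriction of a class within $O(\epsilon)$ of $K_U+(1+s)M$.

By Nadel vanishing and regularity, these non-klt loci are cut out by hypersurfaces of degree bounded independently of $\epsilon$. As $V$ is a component of one of them, both $V$ and $\cN'$ have bounded degree. Let $\epsilon=\epsilon_\mu$ tend to $0$ so slowly that all the above properties hold on $U_\mu$ for the data attached to $\epsilon_\mu$. By boundedness, the resulting subsets are the reductions of closed subsets of $U$. We again call them $V$ and $\cN'$. They satisfy \eqref{eq:ray}, and we have boundaries $B_\mu$ on $V^\nu_\mu$. Let $s$ now denote the limit of the parameters.

Let $U'$ be a minimal model over $V^\nu$ of a resolution of $V^\nu$, and let $f\colon U'\to U$ be the induced morphism. The crepant pull-backs of the $B_\mu$ to $U'_\mu$ are effective by the negativity lemma. They are klt off $f^{-1}(\cN')_\mu$, and they converge to
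\[
M'=f^*(K_U+(1+s)M)-K_{U'} .
\]
So $M'$ is lc off $f^{-1}(\cN')$ by Lemma \ref{lm:transfer}(2).

The map $\NE(U'_\mu)\to\NE(V_\mu)$ is surjective \cite{FL}, so some extremal ray of $\NE(U'_\mu)$ maps onto $R_\mu$. It is negative on $f^*L$ and on $K_{U'}+M'$, and it does not lie in $\NE(f^{-1}(\cN')_\mu)$. Since $\dim U'<n$, this contradicts the induction hypothesis.
\end{proof}

\begin{corollary}\label{cr:semiample}
Let $Y$ be projective, $\bQ$-factorial and klt, with almost all $Y_\mu$ globally $F$-regular. If $L$ is a nef Cartier divisor on $Y$, then $L$ is semi-ample, and so is $L_\mu$ for almost all $\mu$.
\end{corollary}

\begin{proof}
The class $M=L-K_Y$ is lc by Lemma \ref{lm:birational}. By Proposition \ref{pr:nef}, almost all $L_\mu$ are nef. They are semi-ample by Proposition \ref{pr:bpf}.

We now lift as in \cite{Oka}. Fix one such $\mu$ belonging to a flat model of $(Y,L)$, and choose $m$ with $mL_\mu$ free. Since $H^1(Y_\mu,mL_\mu)=0$, its sections extend over a neighbourhood of $\mu$. Hence $mL$ is free.
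\end{proof}

\subsection{Valuations}

A \emph{log smooth model} $(W,E)$ of a variety is a smooth projective birational model with a reduced simple normal crossing divisor. The monomial valuations along the strata of $E$ form finitely many cones $\bR^d_{\ge0}$. We write $r(w)$ for the retraction of $w$ to these cones. Then $w\ge r(w)$ on effective divisors of $W$, and
\[
A_{W,E}(w)=A_W(w)-A_W(r(w))\ge0 ,
\]
with equality exactly when $w=r(w)$. This number does not increase when $(W,E)$ is replaced by a model dominating it \cite[\S\S4--5]{JM}.

Limits of sequences indexed by $k$ are taken along a fixed non-principal ultrafilter. Two positive sequences have the same \emph{order} if their ratio has a finite nonzero limit.

\begin{lemma}\label{lm:lipschitz}
Let $(W,E)$ be a log smooth model with a polarization. There is $C$ with the following property. For every effective $\bQ$-divisor $D$, the function $w\mapsto w(D)$ is Lipschitz with constant $C\deg D$ on each cone, and
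\[
w(D)\le r(w)(D)+C\deg D\cdot A_{W,E}(w)
\]
for all divisorial $w$.
\end{lemma}

\begin{proof}
Cover $W$ by finitely many open sets, each with a finite morphism $\rho\colon W\to\bP^n$ which gives \'etale coordinates $x_1,\dots,x_n$ on that set, with $E=\{x_1\cdots x_j=0\}$. The divisor $\rho^*\rho_*D-D$ is effective. The order of an effective divisor is nondecreasing in each coordinate of a cone, and it does not increase under $r$. So it suffices to treat a polynomial $g$ of degree $e$ in the $x_i$.

Write $g=\sum_\alpha g_\alpha x^\alpha$, where $\alpha\in\bZ_{\ge0}^j$ and $g_\alpha\in\bC[x_{j+1},\dots,x_n]$. Then $r(w)(g)=\min\{w(x^\alpha):g_\alpha\ne0\}$. This gives the Lipschitz bound.

If $g_\alpha\ne0$, then some polynomial of degree at most $(n+1)e$ in the logarithmic vector fields $x_i\partial_i$ $(i\le j)$ and $\partial_i$ $(i>j)$ sends $g$ to $x^\alpha$. Each of these vector fields lowers $w$ by at most $A_{W,E}(w)$, because this number is the order of the logarithmic Jacobian along $w$. Thus $w(x^\alpha)\ge w(g)-(n+1)eA_{W,E}(w)$.
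\end{proof}

\begin{lemma}\label{lm:diophantine}
Let $f\colon\bR^d_{\ge0}\to\bR_{\ge0}$ be Lipschitz and homogeneous of degree one, and let $\theta>0$. There are a finite set $\Sigma\subset\bZ^d_{\ge0}$ on which $f<\theta$, and a constant $C$, such that $\dist(x,\cone\Sigma)\le Cf(x)$ for all $x$.
\end{lemma}

\begin{proof}
Otherwise, exhaust the lattice points with $f<\theta$ by increasing finite sets $\Sigma_k$, and choose $x_k$ with $\dist(x_k,\cone\Sigma_k)>kf(x_k)$.

For a fixed $\Sigma$, the sequence $\dist(x_k,\cone\Sigma)$ has the order of $|\lambda(x_k)|$ for some linear form $\lambda$. Forms giving distinct orders are linearly independent. So we can choose $\Sigma=\{z_i\}$ with the smallest possible order. Rescale so that $\dist(x_k,\cone\Sigma)=1$. Then $f(x_k)\to0$.

Write $x_k=\sum_in_{ik}z_i+y_k$, where $y_k$ is bounded and each $n_{ik}$ is a sequence of integers which is either zero or tends to $+\infty$. Let $y=\lim y_k$, and fix a small $\delta>0$. By Diophantine approximation, $y$ is a convex combination of points $p_l/t_l$ with $p_l\in\bZ^d$, $t_l\in\bZ_{>0}$ and $|p_l-t_ly|<\delta$.

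For a suitable fixed index $k_0$, we have $t_lf(x_{k_0})<\theta/2$ for all $l$, and
\[
z'_l=p_l+t_l\sum_in_{ik_0}z_i
\]
lies within $2\delta$ of $t_lx_{k_0}$. If $\delta$ is small enough, then $z'_l\in\bZ^d_{\ge0}$ and $f(z'_l)<\theta$. Moreover $x_k-(y_k-y)$ lies in the cone spanned by the $z_i$ and the $z'_l$, for almost all $k$. Since $y_k-y\to0$, this contradicts the choice of $\Sigma$.
\end{proof}

\begin{lemma}\label{lm:extraction}
Let $V$ be a klt variety of dimension at most $n$. Let $\Sigma$ be a finite set of prime divisors over $V$ on which $A_{V,D}<\eta$, for some klt pair $(V,D)$. Then there is a projective birational morphism $V_\Sigma\to V$ of Fano type with the following properties.
\begin{enumerate}
\item $V_\Sigma$ is $\bQ$-factorial. The members of $\Sigma$ are divisors on it, and they include all the exceptional ones.
\item If $S$ is their sum, then $(V_\Sigma,S)$ is lc and $-(K_{V_\Sigma}+S)$ is semi-ample over $V$.
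\end{enumerate}
\end{lemma}

\begin{proof}
Extract $\Sigma$ by \cite[Corollary 1.4.3]{BCHM}, and run a $-(K+S)$-MMP over $V$. On every model the crepant pull-back of $D$ is klt and contains $(1-\eta)S$. So the pair with boundary $S$ is lc by Theorem \ref{th:quoted}(1). No component of $S$ is contracted, since it would acquire negative log discrepancy.
\end{proof}

We put $a_\Sigma=A_{V_\Sigma,S}$. For divisible $m$, let $\fb$ be the ideal of functions of order at least $mA_V(E)$ along each $E\in\Sigma$. Then
\begin{equation}\label{eq:aSigma}
a_\Sigma(v)=A_V(v)-v(\fb)/m\ge0 .
\end{equation}
Hence $a_\Sigma$ decreases as $\Sigma$ grows, and it is convex and piecewise linear on the cones of any log resolution of $V$.

The next statement is the form of the conjecture of Jonsson and Musta\c{t}\u{a} that we need. It concerns every valuation computing a threshold, and we deduce it from the theorems of Xu and Birkar.

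\begin{proposition}\label{pr:qm}
Let $V$ be klt of dimension at most $n$, and let $v$ be a valuation with centre $\xi$ and $A_V(v)<\infty$. Suppose that $A_V(v')\ge A_V(v)$ whenever $v'\ge v$ on $\cO_{V,\xi}$. Then $v$ is quasi-monomial.
\end{proposition}

\begin{proof}
We may assume $A_V(v)=1$. Let $\fa_m=\{f\in\cO_{V,\xi}:v(f)\ge m\}$ and $b(u)=A_V(u)-u(\fa_\bullet)$. The hypothesis says that $b\ge0$, and $b(v)=0$. Extending the ground field to the algebraic closure of a purely transcendental extension, we may assume that $\xi$ is closed. The same device makes Theorem \ref{th:quoted}(3) available at non-closed points.

We have $\fa_m\supset\fm_\xi^{Cm}$ for some $C$, so $\fa_m$ is generated in degree $O(m)$. By Lemma \ref{lm:lipschitz}, $b$ is Lipschitz on cones.

Choose $0<\theta\le\eta$ such that $A_V>2\theta$ on all prime divisors. Let $\Sigma$ run over the finite sets of prime divisors with $b<\theta$. Such a divisor $E$ satisfies $A_V(E)\le2\ord_E(\fa_\bullet)\le2C\ord_E(\fm_\xi)$. Lemma \ref{lm:extraction} applies to $\Sigma$, with $D$ a general divisor of $\fa_m^{(1-\delta)/m}$, for $\delta$ small and $m$ large and divisible.

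Let $N$ be as in Theorem \ref{th:quoted}(2), with $NK_V$ Cartier. The ideals
\[
\{f:\ord_E(f)\ge NA_V(E)\text{ for all }E\in\Sigma\}
\]
contain $\fm_\xi^{2CN}$. So one of them, say $\fb$, is contained in all the others. By Theorem \ref{th:quoted}(2), $(V,\fb^{1/N})$ is lc, and every divisor with $b<\theta$ is an lc place of it. By Lemma \ref{lm:diophantine} and convexity, so is every quasi-monomial $u$ with $b(u)=0$. All such $u$ therefore lie in the cones of one log resolution of $\fb$. Applying Lemma \ref{lm:diophantine} to these cones, we find a single $\Sigma$ such that
\begin{equation}\label{eq:qmzero}
a_\Sigma(u)=0\quad\text{for every quasi-monomial $u$ with }b(u)=0 .
\end{equation}

On $V_\Sigma$, remove the divisorial part of $\fa_m$. This gives
\[
b(u)=A_{V_\Sigma}(u)-\sum_{E\in\Sigma}(1-b(E))u(E)-\rho(u),
\]
where $\rho(u)$ is a limit of minima of orders of effective $\bQ$-divisors on $V_\Sigma$. Suppose that $v'\ge v$ at the centre of $v$ on $V_\Sigma$. Then
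\[
0\le b(v')\le A_{V_\Sigma}(v')-A_{V_\Sigma}(v)-\sum_{E\in\Sigma}(1-b(E))(v'(E)-v(E)).
\]
So $v$ computes the threshold of its own valuation ideals on $V_\Sigma$. Theorem \ref{th:quoted}(3) gives a quasi-monomial $v'\ge v$ with $A_{V_\Sigma}(v')=A_{V_\Sigma}(v)$. The last display then yields $b(v')=0$ and $v'(S)=v(S)$. Hence $a_\Sigma(v)=a_\Sigma(v')=0$ by \eqref{eq:qmzero}. An lc place of an lc pair is quasi-monomial.
\end{proof}

We now study limits of valuations. Let $(Y,S)$ be a projective lc pair, with $Y$ $\bQ$-factorial and klt and $S$ reduced. Put $P=-(K_Y+S)$, and let $H$ be semi-ample. Assume:
\begin{equation}\label{eq:star}
\parbox{.8\textwidth}{for every rational $s>0$ there is $D\in|P+sH|_\bQ$ such that $(Y,S+D)$ is lc.}
\end{equation}
Put
\[
\beta(w)=\sup_{s>0}\ \inf\{w(D):D\in|P+sH|_\bQ\},
\]
so that $\beta\le A_{Y,S}$. Fix a log resolution $(W,E)$ of $(Y,S)$. For a stratum $Z$, possibly $W$ itself, define $\beta_Z$ on the valuations of $\bC(Z)$ by the same formula, using the restrictions of those $D$ which do not contain $Z$.

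\begin{proposition}\label{pr:limit}
Let $w_k$ be divisorial valuations with $A_{Y,S}(w_k)$ bounded. There are a stratum $Z$ and a possibly trivial real valuation $v$ of $\bC(Z)$, with $A_Z(v)<\infty$, such that:
\begin{enumerate}
\item $\lim w_k(\fb)=v(\fb\cO_Z)$ for every ideal sheaf $\fb$ on $W$.
\item $\lim\beta(w_k)\le\beta_Z(v)$.
\item If $A_{Y,S}(w_k)-\beta(w_k)\to0$, then $A_{W',E'}(w_k)\to0$ for some log smooth model $(W',E')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E_I$ be the sum of the components $E_i$ with $w_k(E_i)\to\infty$. We have
\[
A_{Y,S}(w)=A_{W,E}(w)+\sum_iA_{Y,S}(E_i)w(E_i).
\]
So the components of $E_I$ are lc places, and $A_{W,E_I}(w_k)$ is bounded. Let $Z$ be the component of their intersection which contains the centres of almost all $w_k$. Work on an affine open set containing the generic points of these centres. We may assume that on it $E_i=\{x_i=0\}$, that $Z$ is cut out by the $x_i$ with $i\in I$, and that $K_W$ is trivial.

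(1) Let $f$ be regular with $f|_Z\ne0$. By inversion of adjunction, $(W,E_I+c\divi f)$ is lc near $Z$ for small $c>0$. So $w_k(f)$ is bounded. Its limit depends only on $f|_Z$, since $w_k(I_Z)\to\infty$. This defines $v$ and proves (1).

Let $(y_j)$ be a transcendence basis of $\bC(Z)$, with lifts $\tilde y_j$ to the local ring of $Z$ in $W$. Write
\[
\bigwedge_{i\in I}d\log x_i\wedge\bigwedge_jd\log\tilde y_j=h\,\omega ,
\]
where $\omega$ generates $K_W+E_I$. Then $h$ is a unit at the generic point of $Z$. The left side is a regular logarithmic form on some model $(W',E')$. Therefore
\[
0\le\lim A_{W',E'}(w_k)\le\lim A_{W,E_I}(w_k)+v(h|_Z).
\]
Take for $(y_j)$ local coordinates adapted to a log smooth model of $Z$ at the centre of $v$, with the non-boundary coordinates being units. Then $-v(h|_Z)$ is the log discrepancy of the retraction of $v$ to that model. By definition, $A_Z(v)$ is the supremum of these numbers. Hence
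\[
\delta:=\lim A_{W,E_I}(w_k)-A_Z(v)\ge0 .
\]
Moreover, the conclusion of (3) holds if $\delta=0$ and $v$ is quasi-monomial or trivial.

(2) Fix $m\ge1$. Let $\fq_s$ be the sum of the multiplier ideals $\cJ(Z,mD|_Z)$, over all $D\in|P+sH|_\bQ$ not containing $Z$. Such $D$ exist by \eqref{eq:star}. The ideals $\fq_s$ decrease as $s\downarrow0$. By Nadel vanishing they become globally generated after one fixed twist. So they equal a fixed ideal $\fq$ for small $s$.

By subadditivity, $v(\fq)\le m\beta_Z(v)$. Choose a section $f$ of $\fq$ on our affine set with $v(f)=v(\fq)$. For almost all $k$, every regular lift $\tilde f$ of $f$ has the same value $w_k(\tilde f)$. Let $s$ and $\epsilon$ be small. Apply the restriction theorem \cite[9.5.1]{Laz} to the components of $E_I$ in turn. It gives a lift $\tilde f$ in the sum of the ideals $\cJ(W,(1-\epsilon)E_I+mD)$. Thus
\[
m\inf_Dw_k(D)\le w_k(\tilde f)+A_{W,E_I}(w_k)+\epsilon\,w_k(E_I).
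\]
Let $\epsilon$ and $s$ tend to $0$, and then take the limit in $k$. Dividing by $m$ and letting $m\to\infty$ gives (2).

(3) Run the MMP on $W$ over $Y$ which produces a dlt model of $(Y,S)$ \cite[Theorem 3.4]{Bir12}. It is an isomorphism outside the exceptional divisors of positive log discrepancy, and in particular at the generic point of $Z$. By adjunction we obtain a $\bQ$-factorial dlt pair $(Z',B)$, birational to $Z$ and mapping to $Y$, such that $K_{Z'}+B$ is the pull-back of $K_Y+S$. By (1),
\[
\lim A_{Y,S}(w_k)=A_{Z',B}(v)+\delta .
\]
By \eqref{eq:star} and adjunction, $\beta_Z\le A_{Z',B}$ on all valuations. So (2) and the assumption give
\[
0\ge A_{Z',B}(v)-\beta_Z(v)+\delta\ge\delta .
\]
Hence $\delta=0$ and $A_{Z'}(v)=v(B)+\beta_Z(v)$. If $v'\ge v$ at the centre of $v$ on $Z'$, then
\[
A_{Z'}(v')\ge v'(B)+\beta_Z(v')\ge A_{Z'}(v).
\]
So $v$ is trivial, or quasi-monomial by Proposition \ref{pr:qm}.
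\end{proof}

\section{Proof of Theorem \ref{th:main}}

Until the last step, $X$ is a projective $\bQ$-factorial klt variety of dimension $n\ge2$ such that $-K_X$ is lc. Put
\[
a(v)=A_X(v)-\sigma_v(-K_X)\ge0 ,
\]
and call a prime divisor over $X$ \emph{small} if $a<\eta$ on it. Fix an ample $H$ with $H-K_X$ ample. We also write $H$ for its pull-backs.

Below, $\Sigma$ is a finite set of small divisors. By Lemma \ref{lm:members} there are klt pairs $(X,D_t)$ with $D_t\sim_\bQ-K_X+tH$, for rational $0<t<1$. For small $t$ we have $A_{X,D_t}<\eta$ on $\Sigma$. So there are only countably many small divisors, and Lemma \ref{lm:extraction} provides $(X_\Sigma,S)$ and $a_\Sigma$. We put $P=-(K_{X_\Sigma}+S)$.

\begin{lemma}\label{lm:onemodel}
For every log smooth model $(W,E)$ there are $\Sigma$ and $C$ such that $a_\Sigma\le C(a+A_{W,E})$ on divisorial valuations.
\end{lemma}

\begin{proof}
We may assume that $(W,E)$ is a log resolution of $X$. By Lemma \ref{lm:lipschitz}, $a$ is Lipschitz on its cones and $a(r(w))\le a(w)+C_1A_{W,E}(w)$. Apply Lemma \ref{lm:diophantine} to $a$ on each cone, and let $\Sigma$ consist of the resulting divisors. By \eqref{eq:aSigma}, $a_\Sigma$ is Lipschitz and vanishes on the subcones they span. So $a_\Sigma(r(w))\le C_2a(r(w))$. Finally $a_\Sigma(w)\le a_\Sigma(r(w))+A_{W,E}(w)$, again by \eqref{eq:aSigma}.
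\end{proof}

\begin{lemma}\label{lm:mmp}
Suppose that $a_\Sigma\le\epsilon A_X+Ca$, where $\epsilon\ge0$ and $C\ge1$. Let $s>2\epsilon$ be rational.
\begin{enumerate}
\item One can run a $(P+sH)$-MMP $X_\Sigma=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ with scaling of $H$. Every such MMP terminates with $P+sH$ semi-ample.
\item Its steps are $P$-negative, and all the pairs $(Y_j,S_j)$ are lc.
\item There is $D\in|P+sH|_\bQ$ with $(X_\Sigma,S+D)$ lc.
\item If $\epsilon=0$, then $a_\Sigma\le4CA_{Y_j}$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose rational numbers $s'\in(2\epsilon,s)$ and $0<c\ll1$, and put $t=cs'/(1+c)$. Let $\fb$ and $m$ be given by Lemma \ref{lm:members} for $-K_X+tH$. Then
\begin{equation}\label{eq:extrapolate}
\begin{split}
(1+c)\bigl(A_X(v)-v(\fb)/m\bigr)-c\,a_\Sigma(v)
&\ge(1+c)\bigl((1-t)a(v)+\tfrac t2A_X(v)\bigr)-c\,a_\Sigma(v)\\
&\ge\tfrac14a(v)+c\bigl(\tfrac{s'}2-\epsilon\bigr)A_X(v)>0 .
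\end{split}
\end{equation}

Let $D_t$ be $1/m$ times the average of many general members of $|m(-K_X+tH)|$. Let $\tilde D_t$ be its crepant pull-back to $X_\Sigma$. Let $H'\sim_\bQ c(s-s')H$ be general and effective, with small coefficients. Put
\[
\Theta=(1+c)\tilde D_t-cS+H' .
\]
Since $\tilde D_t\ge(1-\eta)S$, we have $\Theta\ge(1-2\eta)S$. The divisor $\Theta$ is big, the pair $(X_\Sigma,\Theta)$ is klt by \eqref{eq:extrapolate}, and
\[
K_{X_\Sigma}+\Theta\sim_\bQ c(P+sH).
\]
Also $P+\lambda H$ is nef for large $\lambda$, since $P$ is semi-ample over $X$. So the MMP exists and terminates by \cite[Corollary 1.4.2]{BCHM}.

Each contracted ray is trivial for $P+\lambda H$ with some $\lambda>s$. It is therefore $H$-positive and $P$-negative. The pairs $(Y_j,\Theta_j)$ are klt, so $(Y_j,S_j)$ is lc by Theorem \ref{th:quoted}(1). This proves (2).

Suppose that the MMP ends with a Mori fibre space. On a general fibre, $K+S$ is ample and $K+(1-2\eta)S$ is anti-ample. Then $K+bS\equiv0$ there for some $b\in(1-2\eta,1)$, contrary to Theorem \ref{th:quoted}(1). So $P+sH$ is nef on the last model $Y_j$. It is semi-ample because $\Theta_j$ is big. This proves (1).

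For (3), take a general $D_j\in|P_j+sH_j|_\bQ$, so that $(Y_j,S_j+D_j)$ is lc. Let $D$ be the corresponding member on $X_\Sigma$. Since $H$ is nef, its pull-back to a common resolution is at most that of $H_j$. Hence
\[
w(D)\le w(D_j)+a_\Sigma(w)-A_{Y_j,S_j}(w)\le a_\Sigma(w).
\]

For (4), fix $w$ and choose the members above general with respect to $w$. Then \eqref{eq:extrapolate} gives
\[
A_{Y_j}(w)\ge A_{Y_j,\Theta_j}(w)\ge A_{X_\Sigma,\Theta}(w)\ge a(w)/4\ge a_\Sigma(w)/(4C). \qedhere
\]
\end{proof}

The following is the main step of the proof.

\begin{proposition}\label{pr:comparison}
There are $\Sigma$ and $C$ such that $a_\Sigma\le Ca$ on all divisorial valuations.
\end{proposition}

\begin{proof}
Exhaust the small divisors by increasing finite sets $\Sigma_k$.

\emph{Step 1. For every $\epsilon>0$ there are $\Sigma$ and $C$ with $a_\Sigma\le\epsilon A_X+Ca$.}

Otherwise there are $w_k$ with $A_X(w_k)=1$ and $a_{\Sigma_k}(w_k)>\epsilon+ka(w_k)$. Since $a_{\Sigma_k}\le A_X$, we have $a(w_k)\to0$. The pair $(X,0)$ satisfies \eqref{eq:star} by Lemma \ref{lm:members}, and for this pair $A_X-\beta=a$. So Proposition \ref{pr:limit}(3) gives a model with $A_{W',E'}(w_k)\to0$. By Lemma \ref{lm:onemodel}, $a_\Sigma(w_k)\to0$ for some $\Sigma$. This is a contradiction, because $\Sigma\subset\Sigma_k$ for large $k$.

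\emph{Step 2. Every pair $(X_\Sigma,S)$ satisfies \eqref{eq:star}.}

Given $s>0$, choose $\Sigma'\supset\Sigma$ as in Step 1 with $2\epsilon<s$. Lemma \ref{lm:mmp}(3) gives an lc pair $(X_{\Sigma'},S'+D')$ whose log canonical divisor is $\bQ$-linearly equivalent to $sH$. The map $X_{\Sigma'}\dashrightarrow X_\Sigma$ is a birational contraction over $X$, so it is crepant for this pair. The push-forward of $S'+D'$ is therefore lc, and it contains $S$.

\emph{Step 3.} Suppose that the proposition is false. Then there are $w_k$ with $a_{\Sigma_k}(w_k)>ka(w_k)$. By Lemma \ref{lm:onemodel}, for every log smooth model we have $A_{W,E}(w_k)>0$ for large $k$, and
\[
a(w_k)/A_{W,E}(w_k)\to0 .
\]

We claim that the order of $A_{W,E}(w_k)$ is minimal for some model. If not, there are models $(W_i,E_i)$, $1\le i\le n+2$, each dominating the previous one, with strictly decreasing orders. The difference $A_{W_i,E_i}-A_{W_{i+1},E_{i+1}}$ is the order function of a Cartier divisor on $W_{i+1}$. So its value at $w_k$ equals $w_k(f_i)$ for a fixed rational function $f_i$ and almost all $k$. The sequences $w_k(f_1),\dots,w_k(f_{n+1})$ have distinct orders. Distinct monomials in the $f_i$ thus have distinct values for almost all $k$. Hence the $f_i$ are algebraically independent, which is impossible.

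Take a model of minimal order, and rescale so that $A_{W,E}(w_k)=1$. Then $a(w_k)\to0$. By Lemma \ref{lm:onemodel}, $a_\Sigma(w_k)$ is bounded for some $\Sigma$. By Step 2, Proposition \ref{pr:limit} applies to $(X_\Sigma,S)$.

If $D\in|P+sH|_\bQ$, then $D+\sum_{E\in\Sigma}A_X(E)E$ is the pull-back of a member of $|-K_X+sH|_\bQ$. Therefore $0\le a_\Sigma-\beta\le a$. Proposition \ref{pr:limit}(3) now gives a model with $A_{W',E'}(w_k)\to0$. This contradicts minimality.
\end{proof}

\begin{proposition}\label{pr:termination}
Let $\Sigma$ be as in Proposition \ref{pr:comparison}. There is a $P$-MMP $X_\Sigma\dashrightarrow Y$ which ends with a $\bQ$-factorial klt variety $Y$ such that $(Y,S_Y)$ is lc and $-(K_Y+S_Y)$ is nef.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:mmp} with $\epsilon=0$, we can run the $P$-MMP with scaling of $H$, and it never reaches a Mori fibre space. Suppose that it is infinite. Then the nef thresholds $s_j$ tend to $0$. They are rational, and $P_j+s_jH_j$ is semi-ample on $Y_j$. So there are $m_j$ such that the base ideal $\fb_j$ of $|m_j(P+s_jH)|$ computes the asymptotic orders of $P+s_jH$.

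Choose compatible canonical divisors, and put
\[
\beta_j(w)=a_\Sigma(w)-A_{Y_j,S_j}(w)=w(P)-w(P_j).
\]
These functions increase with $j$. Every member of $|P+sH|_\bQ$ has order at least $\beta_j(w)-s(w(H_j)-w(H))$ at $w$. Equality holds for a general member when $s=s_j$. Since $w(H_j)\ge w(H)$, we get
\begin{equation}\label{eq:squeeze}
w(\fb_j)/m_j\le\beta_j(w)\le\beta(w).
\end{equation}

\emph{Step 1. There is a countable set $\mathcal E\subset\bR$ with the following property. Let $j_k\to\infty$, and let $w_k$ be integer-valued divisorial valuations with $A_{Y_{j_k}}(w_k)$ bounded. Then}
\begin{equation}\label{eq:samelimit}
\lim\beta_{j_k}(w_k)=\lim\beta_{j_k+1}(w_k)\in\mathcal E .
\end{equation}

By Lemma \ref{lm:mmp}(4), $a_\Sigma(w_k)$ is bounded. Let $Z$ and $v$ be given by Proposition \ref{pr:limit}, on a fixed log resolution of $(X_\Sigma,S)$. By \eqref{eq:squeeze}, both limits lie between $\sup_jv(\fb_j\cO_Z)/m_j$ and $\beta_Z(v)$. The first of these numbers is at least the second, by the definition of $\beta_Z$. So all four numbers are equal.

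The valuation $v$ is integer-valued, so the log discrepancies of its retractions are integers. Their supremum $A_Z(v)$ is finite, hence attained. Thus $v$ is monomial on some model, and it is trivial or divisorial.

Let $F\subset\bC$ be a countable algebraically closed field over which the finitely many strata and all the $\fb_j$ are defined. The restriction of $v$ to $F(Z)$ is again integer-valued, and trivial or divisorial. There are countably many such valuations, and this restriction determines the numbers $v(\fb_j\cO_Z)$. This proves Step 1.

\emph{Step 2. The Cartier indices of the $P_j$ are bounded.}

Otherwise there are closed points $y_k\in Y_{j_k}$ at which $P_{j_k}$ has index $r_k\to\infty$. Necessarily $j_k\to\infty$. Let $G_k$ be the finite subgroup of the local class group at $y_k$ generated by $K$ and $S$. Let $V_k$ be the associated abelian cover of an affine neighbourhood of $y_k$.

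This cover is \'etale in codimension one, it is klt, and it has one point over $y_k$. Its Galois group is dual to $G_k$. A divisor with class in $G_k$ pulls back to the divisor of a semi-invariant function, whose character is given by that class. So $V_k$ is Gorenstein with a semi-invariant canonical generator, and $P_{j_k}$ pulls back to $\divi h_k$, where the character of $h_k$ has order $r_k$.

Fix $\alpha\in\bR$. Choose elements $\gamma_k$ of the Galois groups with $\gamma_k^*h_k=e^{2\pi i\alpha_k}h_k$ and $\alpha_k\to\alpha$. Apply Theorem \ref{th:phase}, and restrict the resulting valuations to $\bC(X)$. Along a subsequence we obtain integer-valued divisorial valuations $w_k$ such that $A_{Y_{j_k}}(w_k)$ is bounded and
\[
w_k(P_{j_k})\equiv\ell\alpha_k\pmod\bZ .
\]
Let $r_0P$ be Cartier on $X_\Sigma$. Then $r_0\beta_{j_k}(w_k)\equiv-r_0\ell\alpha_k$ modulo $\bZ$. By Step 1,
\[
r_0\ell\alpha\in-r_0\mathcal E+\bZ .
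\]
Only countably many $\alpha$ satisfy this for some $\ell\ge1$. Since $\alpha$ was arbitrary, we have a contradiction.

\emph{Step 3.} Choose $r$ such that every $rP_j$ is Cartier. Let $y_j$ be a closed point of the exceptional locus of the $j$-th contraction. Apply Theorem \ref{th:phase} to the covers above, with $\gamma_j=1$. Along a subsequence we obtain integer-valued $w_j$ centred at $y_j$, with $A_{Y_j}(w_j)$ bounded.

By the negativity lemma \cite[Lemma 3.38]{KM}, $\beta_{j+1}(w_j)-\beta_j(w_j)$ is positive. It belongs to $\frac1r\bZ$, so it is at least $1/r$. This contradicts \eqref{eq:samelimit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $\dim X\le1$, then $X$ is a point or $\bP^1$. So assume $\dim X\ge2$. Let $\pi\colon X'\to X$ be a minimal model over $X$ of a resolution. It is $\bQ$-factorial and terminal. By Lemma \ref{lm:birational}, almost all $X'_\mu$ are globally $F$-regular and $-K_{X'}$ is lc.

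(1) Apply Propositions \ref{pr:comparison} and \ref{pr:termination} to $X'$. We obtain
\[
X\longleftarrow X'\longleftarrow X'_\Sigma\dashrightarrow Y .
\]
By Lemma \ref{lm:birational}(3) and (1), almost all $Y_\mu$ are globally $F$-regular. So the nef divisor $-(K_Y+S_Y)$ is semi-ample by Corollary \ref{cr:semiample}. Choose a general $0\le D\sim_\bQ-(K_Y+S_Y)$, so that $(Y,S_Y+D)$ is lc.

For every prime divisor $E$ on $X$ we have
\[
A_{Y,S_Y+D}(E)\le A_{Y,S_Y}(E)\le a_\Sigma(E)\le1 .
\]
Hence the crepant transform $\Delta$ of $S_Y+D$ on $X$ is effective. It satisfies $K_X+\Delta\sim_\bQ0$, and $(X,\Delta)$ is lc.

(2) Write $K_{X'}+B=\pi^*K_X$. Then $B\ge0$ by the negativity lemma. We have $A_{X'}(v)=A_X(v)+v(B)$ and $\sigma_v(-K_{X'})\le\sigma_v(-K_X)+v(B)$. So $X'$ is potentially klt. After decreasing $\eta$ there are no small divisors, and $S=0$.

Then $(Y,D)$ is klt for general $D$, and so is $(X,\Delta)$. The divisor $-K_{Y_\mu}$ is nef by Corollary \ref{cr:semiample}, and it is big by \cite[Theorem 4.3]{SS}. Thus $(-K_Y)^n>0$. Therefore $-K_Y$, $-K_{X'}$ and $-K_X$ are big. A klt pair $(X,\Delta)$ with $K_X+\Delta\sim_\bQ0$ and $\Delta$ big shows that $X$ is of Fano type.
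\end{proof}

\section{Concluding discussion: toward the klt case}

Let $X$ be of dense globally $F$-regular type. By Lemma \ref{lm:birational}(2) we may assume that it is $\bQ$-factorial and terminal. In view of Theorem \ref{th:main}(2), Conjecture \ref{cj:SS} would follow from a positive answer to the next question.

\begin{question}
Is $A_X(E)-\sigma_E(-K_X)$ bounded below by a positive constant, as $E$ runs over the prime divisors over $X$?
\end{question}

Proposition \ref{pr:comparison} shows where a failure would have to occur. Indeed $a_\Sigma$ takes discrete values on prime divisors. So every divisor on which $a$ is small enough is an lc place of the single pair $(X_\Sigma,S)$.

Our argument does not exclude such divisors. On $X_\mu$ the corresponding log discrepancies are positive, and so is the volume of $-K_{X_\mu}$. But we have no lower bound for either which is independent of $\mu$. Passing from $-K$ to $-(K+S)$ gives up this margin, and that is why the boundary we obtain is only log canonical.

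Schwede and Smith also ask whether dense globally $F$-split type implies Calabi--Yau type. For a $\bQ$-factorial klt variety of this type, $-K_X$ is still lc. So Propositions \ref{pr:nef}, \ref{pr:comparison} and \ref{pr:termination} apply to it. What is missing is a substitute for Proposition \ref{pr:bpf} and for the vanishing theorem used to lift sections.

\end{document}
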